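# The Kosterlitz essential singularity and the Imbrie–Newman exponent for the inverse-square Ising chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Ising chain with $1/r^2$ interaction we prove that $\log\chi(\beta_c-t)\sim\pi/(\kappa\sqrt t)$, where $\kappa$ is the amplitude of the square-root cusp of $2\beta m^2$ on the ordered side. We also prove the Imbrie–Newman conjecture: at every $\beta>\beta_c$, the truncated two-point function decays with exponent $\min\{2(2\beta m^2-1),2\}$. Neither result assumes a small parameter.

## 1. Results

Let $J(n)>0$ for $n\ge1$, with $J(n)=n^{-2}$ for all large $n$. This includes the pure chain $J(n)=n^{-2}$. Spins $\sigma_i=\pm1$, $i\in\mathbb Z$, have Gibbs weight
$$\exp\Big(\beta\sum_{i<j}J(j-i)\sigma_i\sigma_j+h\sum_i\sigma_i\Big).$$
Let $m(\beta,h)$ be the magnetization of the plus state, $m(\beta)=m(\beta,0)$, and $\beta_c=\inf\{\beta:m(\beta)>0\}$. Put
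$$Q(\beta,h)=2\beta\,m(\beta,h)^2,\qquad Q(\beta)=Q(\beta,0),$$
$$G_\beta(r)=\langle\sigma_0\sigma_r\rangle^+_\beta-m(\beta)^2,\qquad \chi(\beta)=\sum_{r\in\mathbb Z}G_\beta(r).$$

### Previous results

Fröhlich and Spencer [FS] proved $\beta_c<\infty$. Aizenman, Chayes, Chayes and Newman [ACCN] proved the jump predicted by Thouless [T], in the form $Q(\beta_c)\ge1$.

The scaling theory of Anderson, Yuval and Hamann [AYH], Kosterlitz [K] and Cardy [C] predicts that $\log\chi(\beta_c-t)$ diverges like $t^{-1/2}$. Simulations support this [LM]. The best rigorous results are due to Bhattacharya:

- In [B1] he proves $Q(\beta_c)=1$.
- In [B2] he proves the square-root cusp of $Q$ and the logarithmic laws at $\beta_c$. He bounds $\chi$ from below by the length at which a renormalization flow leaves its perturbative region, and notes that an upper bound is missing.

An essential singularity for a different model, the planar XY model, is the subject of [O].

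In the ordered phase, Imbrie [I] proved that $G_\beta$ has decay exponent $2$ at low temperature. Imbrie and Newman [IN] found an intermediate phase with slower decay and conjectured the exponent $\min\{2(Q-1),2\}$. Their bounds match only in the limit $J(1)\to\infty$. In [B1] it is shown that $\chi=\infty$ when $1\le Q<3/2$, and the endpoint of that region is left open.

### New results

**Theorem 1.** There is $\kappa=\kappa(J)\in(0,\infty)$ such that, as $t\downarrow0$,
$$\log\chi(\beta_c-t)\sim\frac{\pi}{\kappa\sqrt t},\qquad Q(\beta_c+t)-1\sim\kappa\sqrt t .$$
In particular, $\big(Q(\beta_c+t)-1\big)\log\chi(\beta_c-t)\to\pi$.

**Theorem 2.** Suppose also that $J$ is nonincreasing. For every $\beta>\beta_c$,
$$\lim_{r\to\infty}\frac{\log G_\beta(r)}{\log r}=-\min\{2(Q(\beta)-1),\,2\}.$$
In particular, $\chi(\beta)<\infty$ when $Q(\beta)>3/2$, so the phase of infinite susceptibility ends at $Q=3/2$.

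The main new content is the sharp upper bound in each theorem. The cusp in Theorem 1 is due to [B2]. We rederive it to identify the constant, and no result of [B1, B2] is assumed. We do not determine prefactors, or whether $\chi$ is finite at $Q=3/2$.

### Method

Reyes-Bustos and Wakayama [RW] compute the heat kernel of the quantum Rabi model in three steps. They write it as a product of $2\times2$ matrices, integrate out the boson exactly, and organize the resulting sum over $\mathbb Z_2$-valued paths into a series in the number of flips.

The $1/r^2$ interaction is produced by a continuum of bosons. In a similar sum over paths, we integrate out one band of bosons at a time, which gives an exact renormalization map (§4). The one-flip term gives its leading eigenvalue, and the two-flip term fixes the sign of its quadratic part. The polymer bookkeeping follows Brydges [Br].

Section 5 shows that the microscopic chain enters the domain of this map. The flow cannot be followed into the disordered phase, so the upper bound on $\chi$ uses a separate energy–entropy inequality (§3), in the spirit of [T, SS].

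A two-state reduction and a tangent calculation like that of §7.3 also appear in [B2]. The Lee–Yang argument in §5 also appears in [B1].

## 2. Preliminaries

Constants $c,C>0$ may change from line to line. We use the GKS, FKG and GHS inequalities, the Lee–Yang theorem, right-continuity of $m$, and the following facts.

- **(F1)** $0<\beta_c<\infty$, and $Q(\beta)\ge1$ for $\beta\ge\beta_c$ [FS, ACCN].
- **(F2)** For $\beta<\beta_c$ we have $\chi<\infty$ [ABF]. For finite $S\ni0$ and $z\notin S$, Simon's inequality [S, DT] holds:
$$\langle\sigma_0\sigma_z\rangle\le\beta\sum_{i\in S,\,j\notin S}J(|i-j|)\langle\sigma_0\sigma_i\rangle\langle\sigma_j\sigma_z\rangle .$$
- **(F3)** If $J$ is nonincreasing, then $G_\beta(r)$ is nonincreasing in $r\ge0$ [MM, H]. It tends to $0$ because the plus state is mixing.

Fix a smooth even function $u\ge0$, supported in $[-\frac12,\frac12]$ and nonincreasing on $[0,\infty)$, with $\int_0^1s\,(u*u)(s)\,ds=1$. Define
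$$C_{a,b}(r)=\int_a^b\lambda^{-3}(u*u)(r/\lambda)\,d\lambda .$$
For $a>0$ this is smooth, nonnegative and positive definite, with range $b$. Also $C_{0,\infty}(r)=r^{-2}$ and $C_{La,Lb}(r)=L^{-2}C_{a,b}(r/L)$.

For large $\lambda$, the truncated coupling $J_\lambda=J-C_{\lambda,\infty}$ is nonnegative and vanishes at distances $\ge\lambda$. Write $\mu_\lambda$ and $\langle\cdot\rangle_\lambda$ for its zero-field Gibbs state, and $m_\lambda(\beta,h)$ for its magnetization. Choose $c_1$ with $\sum_nC_{\lambda,\infty}(n)\le c_1/\lambda$. By GKS and FKG,
$$m_\lambda(\beta,h)\le m(\beta,h)\le m_\lambda(\beta,h+\beta c_1/\lambda).\tag{1}$$

## 3. An energy–entropy inequality

Given $n$, let $S_k$ be the sum of the spins in $(kn,(k+1)n]$.

**Lemma 3.** Fix $\beta_0\ge\beta_c$ and $\varepsilon>0$. For all large $n$, the following holds uniformly in $\beta\le\beta_0$, $h\in[0,1/n]$ and $L\in[1,n]$. If $\mu$ is the plus state at $(\beta,h)$ and $M=m(\beta,h)$, then
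$$\mu(S_1<0,\ S_3<0)\ \ge\ (M^6-n^{-1})\,n^{2-\varepsilon}L^{-2Q(\beta_0)}(n/L)^{-2Q(\beta,1/L)} .$$

*Proof.* Let $\bar\sigma_a^+(x)$ and $\bar\sigma_a^-(x)$ be the averages of the spins in $(x,x+a]$ and $(x-a,x]$.

*Entropy.* Let $p_k=\mu(\bar\sigma^+_a(0)>0\text{ for all }a\le k)$. Consider the walk with steps $\sigma_1,\dots,\sigma_N$. After its last visit to any nonnegative level below its endpoint, it stays strictly above that level. Taking expectations gives $p_1+\dots+p_N\ge NM$, so $\lim p_k\ge M$.

For $x\in(0,n]$ and $x'\in(4n,5n]$, let $\mathcal E_{x,x'}$ be the event that $S_1$, $S_3$, and all the averages $\bar\sigma_a^\pm(x)$, $\bar\sigma_a^\pm(x')$ are positive. By FKG, $\mu(\mathcal E_{x,x'})\ge M^6$.

Flip the spins in $(x,x']$. The new walk has its unique maximum over $(0,n]$ at $x$, and its unique minimum over $(4n,5n]$ at $x'$. The images of these $n^2$ events are therefore disjoint. They all lie in $\{S_1<0,S_3<0\}$.

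*Energy.* The flip multiplies the Gibbs weight by $\exp(-2\beta E_x-2\beta E_{x'}+O(1))$, where
$$E_x=\sum_{a,b=1}^n\frac{\sigma_{x-a+1}\sigma_{x+b}}{(a+b)^2}.$$
Sum by parts in both variables, and use $\sum_{b\ge1}6ab(a+b)^{-4}=a^{-1}+O(a^{-2})$:
$$E_x=\sum_{a,b=1}^n\frac{6ab\,\bar\sigma_a^-\bar\sigma_b^+}{(a+b)^4}+O(1)\le\sum_{a=1}^n\frac{(\bar\sigma_a^-)^2+(\bar\sigma_a^+)^2}{2a}+O(1).$$

Let $\eta>0$ and $h'\ge2/n$. By GKS and Chernoff's bound, the average over a given interval of length $a$ exceeds $m(\beta,h')+\eta$ with probability at most $e^{-h'a\eta/2}$. Apply this with a small fixed $h'$, and with $h'=1/L$. Outside an event of probability $1/n$, all our averages with $a\le n$ satisfy
$$\bar\sigma_a^\pm\le m(\beta_0)+2\eta\quad(a\ge\log^2n),\qquad \bar\sigma_a^\pm\le m(\beta,1/L)+\eta\quad(a\ge L\log^2n).$$
On $\mathcal E_{x,x'}$ they are also positive. For small $\eta$ this gives
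$$2\beta E_x\le Q(\beta_0)\log L+Q(\beta,1/L)\log(n/L)+\tfrac\varepsilon3\log n,$$
and the same bound holds at $x'$. Summing over $x,x'$ proves the lemma. ∎

The next corollary uses $Q(\beta_c)=1$, which is proved independently at the start of §6.

**Corollary 4.**

(a) $Q(\beta_c,h)-1\ge h^{o(1)}$ as $h\downarrow0$.

(b) Let $\delta,\eta>0$. If $L$ is large in terms of $\delta,\eta$, and $\beta<\beta_c$ satisfies $Q(\beta,1/L)\le1-\delta$, then $\chi(\beta)\le3L^{1+\eta}$.

*Proof.* Take $\beta_0=\beta_c$ and $h=1/n$ in Lemma 3.

(a) By GHS, $h\sum_j\langle\sigma_0;\sigma_j\rangle\le M-m(\beta_c)$. Chebyshev's inequality gives $\mu(S_1<0)\le(M-m(\beta_c))/M^2$. Now apply the lemma with $L=n$.

(b) Take $n=\lceil L^{1+\eta}\rceil$ and $\varepsilon$ small. The lemma gives $M^6\le n^{-1}+n^\varepsilon(n/L)^{-2\delta}$, so $M\le n^{-c}$.

In zero field, GKS gives $\langle e^{S_1/n}\rangle\le e^M$. Hence $\langle S_1^2\rangle\le4Mn^2$ and $\sum_{|i|\le n/2}\langle\sigma_0\sigma_i\rangle\le8Mn$. Put
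$$\phi_k=\beta\sum_{|i|\le k<|j|}J(|i-j|)\langle\sigma_0\sigma_i\rangle .$$
Then $\sum_{k\le n/2}\phi_k\le CMn\log n$, so $\phi_k\le\frac12$ for some $k\le n/2$. Summing (F2) over $z$ gives $\chi\le2k+1+\chi/2$. ∎

## 4. The renormalization map

Fix $\beta_0\ge\beta_c$ and put
$$g_0=\sqrt{\beta_0}\,m(\beta_0),\qquad R=2\sqrt{\beta_0}+2,\qquad H_1=1+3c_1R.$$
*Blocks* are unit intervals with integer endpoints. For a complex $C^1$ function $f$ on a union of blocks, let $[f]$ be the sum over those blocks of $\max(\sup|f|,\sup|f'|)$.

Let $B$ be a large power of $6$, and let $\zeta$ be the centred Gaussian field with covariance $\Gamma=C_{1/6,B/6}$. The function $\Gamma$ and its first four derivatives are $O((1+r^2)^{-1})$, uniformly in $B\le\infty$. So on any $n$ blocks, $[\zeta]$ has mean $O(n)$ and is a supremum of linear functionals of variance $O(n)$. Gaussian concentration gives $C_0$, independent of $B$, such that on any $n$ blocks
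$$\mathbb E\exp\big(2R[\zeta+g\,\Gamma*s]\big)\le(C_0/4)^n\qquad(|g|\le R/2,\ \sup|s|\le1).\tag{2}$$
We take $C_0$ large enough to cover also the covariance $\tilde\Gamma$ of §6. Set $A=\max\{4C_0^2,\,2e^{R(H_1+1)}\}$.

An *activity* is a sequence $K=(K_n)_{n\ge1}$ of $2\times2$ matrices $K_n^{ab}(f)$, $a,b=\pm$. Each entry is entire in $f\in C^1([0,n])$, and $K_n^{-a,-b}(-f)=K_n^{ab}(f)$. Activities of finite norm form a Banach space, where
$$\|K\|=\sum_nA^n\|K_n\|,\qquad\|K_n\|=\max_{a,b}\sup_fe^{-R[f]}|K_n^{ab}(f)| .$$
Let $\iota$ change the sign of the off-diagonal entries. On a single block put $V_g(f)=\operatorname{diag}(e^{g\int f},e^{-g\int f})$.

On a circle of $N$ blocks, define $Z_N(g,K;f)$ as a sum over proper subsets of the blocks. Each term is the trace of an ordered product. A block outside the subset contributes $V_g$, and a maximal run of $n$ blocks in the subset (a *polymer*) contributes $K_n$.

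We say that $(g,K)$ *represents the chain at scale $L$* if, for some $\gamma>0$,
$$\sum_{\sigma\in\{\pm1\}^{\mathbb Z/NL\mathbb Z}}\exp\Big(\beta\sum_{i<j}J_{L/6}\,\sigma_i\sigma_j+\frac{\sqrt\beta}{L}\sum_i\sigma_if(i/L)\Big)=\gamma^N\Big(Z_N(g,K;f)+O(NA^{-N}e^{R[f]})\Big),\tag{3}$$
uniformly in large $N$ and in $f$. The couplings are evaluated at the distance on the circle.

**Lemma 5.** For $(g,K)$ near $(g_0,0)$ and $H$ near $[1,H_1]$, there is an analytic, $\iota$-invariant function $p(g,K,H)$ with $p(g,0,H)=gH$, such that (3) implies
$$\sqrt\beta\;m_{L/6}(\beta,\sqrt\beta H/L)=\partial_Hp(g,K,H).$$

*Proof.* Take $f\equiv H$ and put $\mathcal M(z)=zV_g(1+\sum_nz^nK_n)$. Cutting the circle before each $V_g$ gives
$$\sum_NZ_Nz^N/N=-\log\det(1-\mathcal M(z)).$$
At $K=0$ the determinant has zeros $e^{\pm gH}$. By Rouché's theorem, for small $K$ it has exactly one zero $z_0$ in $|z|\le1$. This zero is simple and close to $e^{-gH}$. Thus $Z_N=z_0^{-N}+O(1)$, and we take $p=-\log z_0$. ∎

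**Proposition 6.** There is an analytic map $(g,K)\mapsto(g',K')$, defined near $(g_0,0)$, that takes representations at scale $L$ to representations at scale $BL$. It preserves reality, commutes with $\iota$, and has the form
$$g'=g+d_g(K),\qquad K'=\mathcal L_gK+O_B(\|K\|^2).$$
Here $d_g$ and $\mathcal L_g$ are linear, and $d_g$ vanishes on off-diagonal activities. With constants independent of $B$,
$$\begin{aligned}\|\mathcal L_gK\|&\le C\|K\|/B&&(K\text{ diagonal}),\\ \mathcal L_gK&=B^{1-2g^2}\big(\ell_g(K)\,\Theta+O(\|K\|/B)\big)&&(K\text{ off-diagonal}),\end{aligned}\tag{4}$$
where the functional $\ell_g$ and the activity $\Theta$ have norm at most $C$.

*Proof.* In (3), on a circle of $BN$ blocks, replace $f$ by $\zeta+\tilde f$, where $\tilde f(t)=B^{-1}f(t/B)$. Average over $\zeta$. Up to a constant per site, the left side becomes the left side at scale $BL$. We now rewrite the right side.

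*Extraction.* Let $s^{ab}(t)$ equal $a$ for $t<0$ and $b$ for $t\ge0$. Put
$$\hat K_n^{ab}(f)=K_n^{ab}(f)\,e^{-gb\int_0^nf},\qquad F_n^{ab}(f)=\mathbb E\,\hat K_n^{ab}(f+\zeta+g\,\Gamma*s^{ab}),$$
$$d=\sum_{n\le B/8}DF_n^{++}(0)[1],\qquad\alpha=\sum_{n\le B/8}F_n^{++}(0)-dg\int\Gamma,\qquad g'=g+d.$$
Expand each $V_g$ as $e^\alpha V_{g'}+D$, and factor out $e^\alpha$ per block. Note that $\|D\|\le C\|K\|$. Call the polymers and the $D$-blocks *objects*.

*Integration.* Fix the objects and all matrix indices. Let $s(t)=\pm1$ be the path that equals the index on each $V_{g'}$-block and the right index on each object. By the Cameron–Martin formula, the averaged weight is $\exp(\frac12BNg'^2\int\Gamma)$ times
$$e^{g'\int s\tilde f}\,\exp\Big(-\frac{g'^2}4\iint\Gamma(t-t')\big(s(t)-s(t')\big)^2\Big)\;\mathbb E\prod_{\text{objects}}\hat K(\tilde f+\zeta+g'\,\Gamma*s).\tag{5}$$
Here $\hat K$ is formed from the object's activity, using $g'$. The middle factor has modulus at most $1$. For a single flip it equals $B^{-2g'^2}$, because $\int_0^\infty r\,\Gamma(r)\,dr=\log B$.

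*Reblocking.* Group the blocks into coarse blocks of length $B$. If an object of length $n$ starts in coarse block $k$, define its *closure* to be the coarse blocks $k,\dots,k+\lceil n/B\rceil$. The new polymers are the components of the union of the closures.

Distinct new polymers are at distance at least $B$, and $\Gamma$ has range $B/6$. Hence (5) factorizes over them. Let $K'$ on a coarse interval be the sum of the corresponding factors, over all families of objects whose closures have that interval as their union.

By (2), an object of length $n$ contributes at most $C_0^n$ times its norm, including the sum over its index. Within a family, each object starts less than $3B$ after the previous one ends. Moreover,
$$A^{1+\lceil n/B\rceil}C_0^n\le A^2\,2^{-n}A^n .$$
So families of $p$ objects contribute at most $(CB\|K\|)^p$ to $\|K'\|$. This proves analyticity and the quadratic remainder. Single polymers of length greater than $n_1$ contribute at most
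$$BA^22^{-n_1}\sum_{n>n_1}A^n\|K_n\|.\tag{6}$$

The same count bounds the families whose closures cover the circle by $O(NA^{-N}e^{R[f]})$. The old error term in (3) obeys this bound too, by (2) and $(C_0/A)^B\le A^{-1}$. Thus (3) holds at scale $BL$, with
$$B^{-1}\log\gamma'=\log\gamma+\alpha+\tfrac12g'^2\!\int\Gamma-\beta\Gamma(0)/(2L).\tag{7}$$
The map commutes with $\iota$, because a new polymer is off-diagonal exactly when it contains an odd number of off-diagonal objects.

*Linear part.* By (6) we may discard lengths $n>B/8$. Put $f_k(t)=B^{-1}f((k+t)/B)$. Then
$$(\mathcal L_gK)_2^{ab}(f)=B^{-2g^2\mathbf 1_{a\ne b}}\sum_{k=0}^{B-1}\exp\Big(g\int_0^2s^{ab}(t-k/B)f(t)\,dt\Big)F^{ab}(f_k).\tag{8}$$
Here $F^{ab}=\sum_{n\le B/8}F_n^{ab}$, plus the contribution of $D$ when $a=b$. For $a=b=+$, that contribution is $-\alpha-d(g\int\Gamma+\int_0^1f)$.

On $[0,n]$ we have
$$[f_k]\le n[f]/B\le[f]/8,\qquad[f_k-f_k(0)]\le n^2[f]/B^2 .$$
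Also $|F_n^{ab}(\psi)|\le C_0^n\|K_n\|e^{2R[\psi]}$. Our choice of $\alpha$ and $d$ gives $F^{aa}(0)=DF^{aa}(0)[1]=0$. Taylor's formula and Cauchy's estimates therefore give
$$|F^{aa}(f_k)|\le CB^{-2}\|K\|e^{R[f]/2},\qquad|F^{-+}(f_k)-F^{-+}(0)|\le CB^{-1}\|K\|e^{R[f]/2}.$$
This proves (4), with $\ell_g(K)=F^{-+}(0)$ and with $\Theta$ the average over $k$ of the off-diagonal exponentials in (8). ∎

## 5. The microscopic chain enters the domain of the map

**Proposition 7.** For every $\varepsilon_0>0$ there is $L_0$ such that the following holds for all large $k$, with $L=6^kL_0$. There is an analytic family $K(\beta)$, defined near $\beta_0$, with $\|K(\beta)\|\le\varepsilon_0$. For real $\beta$ it is real, and $(g_0,K(\beta))$ represents the chain at scale $L$.

*Proof.* Until the last step, $\beta=\beta_0$ and $m=m(\beta_0)$. A *bond* $b=(z,\lambda)$ is the open interval with centre $z$ and length $\lambda$. With $\bar u=\int u$, put
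$$\sigma_b=\frac1{\bar u\lambda}\sum_iu\Big(\frac{z-i}\lambda\Big)\sigma_i,\qquad d\nu=\frac{\beta\bar u^2}2\,\frac{dz\,d\lambda}{\lambda^2}.$$
The integral of $\sigma_b^2\,d\nu$ over bonds with lengths in $[a,a']$ is $\frac\beta2\sum_{i,j}C_{a,a'}(i-j)\sigma_i\sigma_j$.

**Step 1: the truncated chain is ordered on its own scale.** By (1), $m_\lambda(\beta,H/\lambda)\to m$ as $\lambda\to\infty$ whenever $H>\beta c_1$. By Lee–Yang, these functions of $H$ are analytic with positive real part in $\operatorname{Re}H>0$. Vitali's theorem extends the convergence to every $H>0$.

Let $\lambda_1=(1-\eta)\lambda$, $\Omega=\beta C_{\lambda_1,\lambda}$ and $\omega=\sum_n\Omega(n)\asymp_\eta1/\lambda$. Add the interaction $\frac12\sum_{i,j}\Omega(i-j)\sigma_i\sigma_j$ to the $J_{\lambda_1}$ chain. Since $\sum\Omega(i-j)(\sigma_i-m)(\sigma_j-m)\ge0$, the pressure rises by at least
$$\int_0^{m\omega}m_{\lambda_1}(\beta,h)\,dh-\tfrac12m^2\omega=\big(\tfrac12m^2+o(1)\big)\omega .$$
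By convexity, it rises by at most $\frac12\sum_n\Omega(n)\langle\sigma_0\sigma_n\rangle_\lambda$. This is $(\frac12+o(1))\omega$ times an average of $\langle\sigma_b^2\rangle_\lambda$ over bonds with lengths in $[\lambda_1,\lambda]$. Those expectations differ from one another by $O(\eta+1/\lambda)$. Letting $\eta\to0$, we obtain
$$a(\lambda):=\inf_z\langle\sigma_{(z,\lambda)}^2\rangle_\lambda\ge m^2-o(1).$$

Now let $\mathcal A$ be a bounded measurable set of bonds, with large lengths not exceeding $\Lambda$. Then
$$\Big\langle\exp\Big(-\int_{\mathcal A}\sigma_b^2\,d\nu\Big)\Big\rangle_\Lambda\le\exp\Big(-\int_{\mathcal A}a(\lambda)\,d\nu\Big).\tag{9}$$
To see this, remove these bonds from the interaction, restore them in order of increasing length, and differentiate the logarithm of the partition function. When a bond of length $\lambda$ is restored, all couplings are at least $J_\lambda$. By GKS, the expectation of $\sigma_b^2$ at that moment is at least $a(\lambda)$.

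**Step 2: a Peierls bound across scales.** Fix a small $\varepsilon<m/7$. Call an interval $I$ *regular with sign $\tau$* if
$$\Big|\sum_{i\in I'}(\sigma_i-m\tau)\Big|\le\varepsilon|I|\quad\text{for every subinterval }I'.$$
We claim that for some $L_0$, all $\Lambda$, and all disjoint intervals $I_1,\dots,I_p$ with lengths in $[L_0,7\Lambda]$,
$$\mu_\Lambda(I_1,\dots,I_p\text{ are all irregular})\le\varepsilon^p.\tag{10}$$

Choose $\theta$ small, then $\eta$ small, then $L_0$ large. Call an interval $I$ of length $\ell$ *high* if some subinterval has $|\sum_{I'}\sigma_i|>m|I'|+\eta\ell$. Fix $h>0$ with $m(\beta,h)\le m+\eta/2$. By GKS and Chernoff's bound, given disjoint intervals of lengths $\ell_i$ are all high with probability at most $\prod_i2\ell_i^2e^{-h\eta\ell_i/2}$.

Let $\mathcal A(I)$ be the set of bonds inside $I$ with lengths in $[\theta^2\ell,\theta\ell]$. It has $\nu$-measure at most $C\theta^{-2}$. Put
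$$Y_I=\int_{\mathcal A(I)}(m^2-\sigma_b^2)\,d\nu .$$
Suppose $I$ is irregular but not high. Since $u$ is a mixture of indicators of intervals, $|\sigma_b|\le m+C\eta\theta^{-2}+C/\lambda$ on $\mathcal A(I)$. The negative part of the integrand therefore contributes at most $1$.

For each length $\lambda$, some bond in $\mathcal A(I)$ has $|\sigma_b|\le m-\varepsilon/4$. Otherwise, by continuity in $z$, all these $\sigma_b$ would be within $\varepsilon/4$ of a single value $m\tau$. Integrating in $z$ would then show that $I$ is regular.

Since $\sigma_b$ is $C/\lambda$-Lipschitz in $z$, it follows that $Y_I\ge c\varepsilon^2\log(1/\theta)-1$. On the other hand, (9) gives $\langle\exp\sum_iY_{I_i}\rangle_\Lambda\le e^p$. By Markov's inequality and our choice of constants, $p$ given intervals are all irregular but not high with probability at most $(\varepsilon^2/4)^p$.

The same bound holds for all of them being high. Summing over the $2^p$ assignments of the two types, and keeping the majority type, proves (10).

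**Step 3: good intervals.** The level-$l$ intervals are the cells of the standard partition of $\mathbb Z$ into intervals of length $6^lL_0$. For $l\ge1$, each has six children. Call an interval *good* if it is regular and at most one of its children is not good. A regular child of a regular parent has the same sign as the parent.

An interval that is not good is either irregular or has two children that are not good. Iterating this produces families of disjoint irregular intervals. By (10), and since $\varepsilon+\binom62(2\varepsilon)^2\le2\varepsilon$, any $p$ given disjoint intervals of length at most $7\Lambda$ all fail to be good with probability at most $(2\varepsilon)^p$.

From now on, $L=6^kL_0$ and $\Lambda=L/6$.

**Step 4: swapping two copies.** This is a two-replica cluster move, as in [RMC]. Let $\sigma,\sigma'$ be configurations on a level-$k$ interval, and put $q=(\sigma-\sigma')/2$. Inside this interval, sample a Poisson process consisting of:

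- intervals $(i,j)$, with intensity $2\beta J_{L_0}(j-i)(q_iq_j+|q_iq_j|)$;
- bonds with lengths in $(L_0,\Lambda]$, with intensity $2q_b^2\,d\nu$.

A *cut* is a half-integer in the four middle children that no sampled interval covers. Let $c_x(\sigma,\sigma')$ be the probability that $x$ is the leftmost cut.

Exchange $\sigma$ and $\sigma'$ to the right of $x$. The only part of the combined Gibbs exponent that changes is
$$2\beta\sum_{i<x<j}J_\Lambda(j-i)q_iq_j .$$
Up to invariant terms, this is the total intensity of the intervals covering $x$. Given that $x$ is uncovered, the probability that it is the leftmost cut depends only on spins to its left. Hence *the product of the two Gibbs weights and $c_x$ is invariant under the exchange*.

Suppose both copies are good with the same sign. We claim that, for large $k$,
$$\sum_xc_x\ge1-\varepsilon.\tag{11}$$
Call a level-$l$ interval *open* if some half-integer in its four middle children is not covered by a sampled interval of length at most $6^{l-1}L_0$. This depends only on sampled intervals inside it. Let $s_l$ be the least probability of being open, over pairs of configurations that are good there with equal signs. Then $s_1>0$.

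For $l\ge2$, regularity gives $|q_b|\le C\varepsilon$ for all bonds inside the interval with lengths in $(6^{l-2}L_0,6^{l-1}L_0]$. These bonds have $\nu$-measure $O(1)$, so with probability at least $1-C\varepsilon^2$ none is sampled. At least two middle children are good for both copies. By independence,
$$s_l\ge(1-C\varepsilon^2)\big(1-(1-s_{l-1})^2\big).$$
Hence $\liminf s_l\ge1-2C\varepsilon^2$, which proves (11).

**Step 5: the transfer matrix is nearly of rank two.** Under $\mu_\Lambda$, the configurations $\xi$ on the last sixths of successive level-$k$ intervals form a Markov chain. Call its kernel $P$ and its stationary law $\pi$. Given $\xi$, the next interval has configuration $\sigma$, with last sixth $\xi'$, with probability
$$e^{\mathcal H(\xi,\sigma)}\,\frac{r(\xi')}{\gamma\,r(\xi)} .$$
Here $\mathcal H$ is the Gibbs exponent within $\sigma$ and between $\xi$ and $\sigma$, and $(\gamma,r)$ is the Perron eigenpair.

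Define $T(f)(\xi,\xi')$ by inserting the factor $\exp(\sqrt\beta L^{-1}\sum\sigma_if(i/L))$ and summing over $\sigma$. The left side of (3) equals $\gamma^N\operatorname{Tr}\prod T$.

Let $\tau(\xi)$ be the sign of $\sum\xi_i$, with ties broken by the first spin. Put $\pi_a=\pi(\,\cdot\mid\tau=a)\le2\pi$, and
$$T_*(f)(\xi,\xi')=e^{g_0\tau(\xi)\int f}\,\pi_{\tau(\xi)}(\xi').$$

Call a step *good* if $\sigma$ is good and the concatenation $\xi\sigma$ is regular. On a good step, $\tau(\xi)$, $\tau(\xi')$ and the sign of $\sigma$ agree. Apply (10) and Step 3, treating even and odd steps separately. Then $p$ given steps are all bad with probability at most $\varepsilon_1^p$, where $\varepsilon_1=2(2\varepsilon)^{1/4}$.

Let $P_{\rm bad}$ be the part of $P$ coming from bad steps, and put
$$M=P_{\rm bad}+\varepsilon_1P,\qquad\Xi(\xi,\xi')=\pi(\xi'),\qquad\bar E=M+M\Xi+\Xi M .$$
Then $\pi M^n\mathbf 1\le(2\varepsilon_1)^n$. Since $\Xi=\mathbf 1\pi$, it follows that $\pi\bar E^n\mathbf 1\le(6\varepsilon_1)^n$.

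With $a=\tau(\xi)$, we have three entrywise bounds.

1. $|T(f)-e^{g_0a\int f}P|\le Ce^{R[f]}M$. This follows by summation by parts on good steps.
2. $|\pi_aP-\pi_a|\le2\pi P_{\rm bad}$, because $\tau$ changes only on bad steps.
3. $|P(\xi,\cdot)-\pi_aP|\le C\bar E(\xi,\cdot)$.

To prove the third, run a second step independently from a state with law $\pi_a$. Write the difference as the expectation of $\mathbf 1\{\sigma\text{ ends in }\xi'\}-\mathbf 1\{\sigma'\text{ ends in }\xi'\}$, and insert $1=\sum c_x+(1-\sum c_x)$. The terms containing $c_x$ cancel by Step 4. By (11), the remaining factor is at most $\varepsilon$ plus the indicators that the two steps are bad. This gives the third bound.

Together these bounds show that $E=T-T_*$ satisfies $|E(f)|\le Ce^{R[f]}\bar E$. Now vary $\beta$ in $T$, keeping $r$, $\gamma$ and $T_*$ fixed. Since $\bar E$ is a finite matrix with positive entries, the bound persists, with $2C$, in a complex neighbourhood of $\beta_0$.

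Finally, expand $\operatorname{Tr}\prod(T_*+E)$. This gives (3), with
$$K_n^{ab}(f)=\pi_a\,E(f|_{[0,1]})\cdots E(f|_{[n-1,n]})\,\mathbf 1_{\{\tau=b\}},\qquad\|K_n\|\le2(C\varepsilon_1)^n .$$
The error term is $\operatorname{Tr}\prod E$, which is at most $(\min\pi)^{-1}(C\varepsilon_1)^Ne^{R[f]}$ in modulus. Taking $\varepsilon$ small completes the proof. ∎

We write $(g_j,K_j)$ for the orbit of $(g_0,K(\beta))$. From now on, $L_j=B^jL$ and $h_j=\sqrt\beta/L_j$. By (1) and Lemma 5, as long as the orbit remains near $(g_0,0)$,
$$\partial_Hp(g_j,K_j,1)\le\sqrt\beta\,m(\beta,h_j)\le\partial_Hp(g_j,K_j,H_1).\tag{12}$$

## 6. The ordered phase: proof of Theorem 2

Suppose $x=Q(\beta_0)-1>0$, and put $\bar x=\min(x,1)$. Fix $\varepsilon\in(0,\bar x)$ and let $\theta=B^{-\bar x+\varepsilon}$. For large $B$, (4) gives $\|\mathcal L_g\|\le\theta/2$ near $g_0$. So every orbit that starts close enough to $(g_0,0)$, real or complex, stays close to it and satisfies $\|K_j\|\le C\theta^j$.

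If this applied at $\beta_0=\beta_c$, then (12) would give $m(\beta)>0$ for some $\beta<\beta_c$. Hence $Q(\beta_c)=1$, as found in [B1].

Now let $\beta=\beta_0>\beta_c$, so that $x>0$ by (F1). Write $G=G_\beta$.

**Upper bound.** We measure $G$ by perturbing the couplings on one scale. Let $\mathcal P$ be the zero-field pressure of the full chain. Truncation at scale $L_j$ changes the pressure by $O(1/L_j)$, and so does the field $h_j$. Thus $\mathcal P=\lim_jL_j^{-1}\log\gamma_j$. By (7),
$$L_j\mathcal P=b_j+\Phi(g_j,K_j),\qquad\Phi(g,K)=\sum_{i\ge0}B^{-i}\Big(\alpha_i+\tfrac12g_{i+1}^2\int\Gamma\Big).$$
The sum is along the orbit of $(g,K)$, and $b_j$ collects $\log\gamma_j$ and the terms containing $\Gamma(0)$. The function $\Phi$ is analytic and $\iota$-invariant.

At step $j$ only, replace $\Gamma$ by $\tilde\Gamma=\Gamma+\eta q$, where
$$q(r)=\sum_\pm\big(C_{1/6,1}(r\pm3)-C_{1/6,1}(r\pm25)\big).$$
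For small fixed $\eta>0$, both $\tilde\Gamma$ and its Fourier transform are nonnegative, and it has range $B/6$. The construction of the map therefore applies to it.

The resulting chain has couplings $J(r)+\eta L_j^{-2}q(r/L_j)$. Since $q(0)=0$, its pressure satisfies
$$L_j\tilde{\mathcal P}=b_j+\tilde\Phi(g_j,K_j),$$
where $\tilde\Phi$ is analytic, $\iota$-invariant and independent of $j$.

Since $\int q=0$, the difference $\tilde\Phi-\Phi$ vanishes at $K=0$. Its linear term vanishes on off-diagonal activities, by symmetry. It also vanishes on diagonal activities of length at most $2$. Indeed, for these the linearized step depends only on $\int\Gamma$ and on $\Gamma|_{[-2,2]}$, and neither has changed. Thus
$$L_j|\tilde{\mathcal P}-\mathcal P|\le C(\|K_j\|^2+\rho_j),\qquad\rho_j=\sum_{n\ge3}A^n\|(K_j)_n\| .$$
Objects of length at most $B$ have closures of length $2$. So (6) gives $\rho_{j+1}\le BA^22^{-B}\rho_j+C\|K_j\|^2$, and hence $\rho_j\le C\theta^{2j}$.

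On the other hand, convexity of the pressure and (F3) give
$$L_j(\tilde{\mathcal P}-\mathcal P)\ge\frac{\beta\eta}{L_j}\sum_{r\ge1}q(r/L_j)\langle\sigma_0\sigma_r\rangle^+\ge c\big(G(4L_j)-G(24L_j)\big).$$
Use $\log_6B$ consecutive values of $k$ in Proposition 7. We obtain
$$G(4\ell)-G(24\ell)\le C\ell^{-2\bar x+2\varepsilon}$$
for all large $\ell$ in a geometric progression of ratio $6$. Telescoping and using (F3) gives $G(r)\le r^{-2\bar x+o(1)}$.

**Lower bound.** Condition on all spins except $\sigma_0$ and $\sigma_r$. By FKG, $G(r)$ is at least the mean conditional covariance. The conditional fields are bounded, so this is at least $cJ(r)$. That settles the case $x\ge1$.

Let $x<1$ and $m=m(\beta)$. By Hoeffding's identity,
$$\operatorname{Cov}(S_1,S_3)=\iint\operatorname{Cov}(\mathbf 1_{S_1\le a},\mathbf 1_{S_3\le b})\,da\,db .$$
The integrand is nonnegative by FKG. Restricting to $a,b\in[0,mn/2]$ and using (F3), we get
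$$G(n)\ge\tfrac14m^2\big(\mu(S_1<0,S_3<0)-\mu(S_1\le mn/2)^2\big).$$
Lemma 3, with $h=0$ and $L=n$, bounds the first probability below by $n^{-2x-o(1)}$. By Chebyshev's inequality and the upper bound just proved, the subtracted square is at most $n^{-\min(4x,2)+o(1)}$. This is negligible because $0<x<1$. ∎

## 7. The transition: proof of Theorem 1

Take $\beta_0=\beta_c$, so that $2g_0^2=1$.

### 7.1 Normal form

Let $\zeta_\infty$ be the centred Gaussian field with covariance $C_{1/6,\infty}$. Define the flip fugacity
$$y_g(K)=\sum_n\mathbb E\,\hat K_n^{-+}\big(\zeta_\infty+g\,C_{1/6,\infty}*s^{-+}\big).$$
By (2), this is a bounded functional.

Its value is unchanged if the jump of $s=s^{-+}$ is moved within $[0,n]$, both in the shift and in the definition of $\hat K$. Indeed, if $s'$ is the new step function, the Cameron–Martin factor is
$$\exp\big(-\tfrac12g^2\langle s'-s,\;C_{1/6,\infty}*(s'+s)\rangle\big).$$
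This equals $1$, by reflection about the midpoint of the two jumps.

In the $k$th term of (8), and likewise for longer polymers, move the jump to $k/B$. Since $C_{1/6,\infty}=\Gamma+C_{B/6,\infty}$, we obtain
$$y_g(\Theta)=1,\qquad y_g(\mathcal L_gK)=B^{1-2g^2}y_g(K).$$
By (4), $y_g=\ell_g+O(1/B)$ on off-diagonal activities. Hence $\mathcal L_g$ has norm $O(1/B)$ on $\ker y_g$, for $g$ near $g_0$.

A Neumann series now gives an off-diagonal eigenvector $\Theta_g$ with eigenvalue $B^{1-2g^2}$, with $y_g(\Theta_g)=1$ and $\|\Theta_g\|\le C$. Let $\Pi_g=1-\Theta_gy_g$. Fix $B$ so large that $\|\mathcal L_g\Pi_g\|\le\frac14$. We use the coordinates
$$y=y_g(K),\qquad w=\Pi_gK,\qquad X=(2\tilde g^2-1)\log B,$$
where $\tilde g=g+d_g\big((1-\mathcal L_g\Pi_g)^{-1}w\big)$.

Setting $K=y\Theta_g+\Pi_gw$ extends the map to all small $(X,y,w)$. The choice of $\tilde g$ removes from $X'-X$ the terms linear in $(y,w)$. At $w=0$, the symmetry $\iota$ makes $X'$ even and $y'$ odd in $y$. With $\rho=|X|+|y|$, the analytic map therefore satisfies
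$$\begin{aligned}X'&=X-ay^2+O\big(\rho y^2+\|w\|(|y|+\|w\|)\big),\\ y'&=e^{-X}y+O\big(|y|^3+\|w\|(|y|+\|w\|)\big),\\ w'&=\mathcal L_g\Pi_gw+O(y^2+\|w\|^2)\end{aligned}\tag{13}$$
for some real $a$. The same symmetry gives, uniformly in $H\in[1,H_1]$,
$$2(\partial_Hp)^2=1+X/\log B+O(y^2+\|w\|).\tag{14}$$
By (12), the right side of (14), evaluated at step $j$, also describes $Q(\beta,h_j)$.

*The coefficient $a$ is positive.* Start the map from $g=g_0$ and the activity whose only component is $K_1=\epsilon\begin{pmatrix}0&1\\1&0\end{pmatrix}V_g$. Then $Z_N$ is a sum over $\pm1$-valued paths $s$, with weight $\epsilon$ per flip.

After $j$ steps, $\partial_Hp/g_0$ at $H=1$ is the mean of $s$ in this gas of flips, with interaction $g_0^2C_{1/6,B^j/6}$ and field $g_0B^{-j}$. This is a finite-range chain whose all-plus state is nondegenerate at $\epsilon=0$. To second order, the mean is $1-2\epsilon^2\sum_{r\ge2}r\,v(r)$, where the two-flip weight is
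$$v(r)=\exp\Big(-2g_0rB^{-j}-\int_{[0,r]}\int_{[0,r]^c}C_{1/6,B^j/6}(t-t')\,dt'\,dt\Big).$$
For $r\le B^j$ we have $v(r)\ge cr^{-2}$. So the $\epsilon^2$-coefficient of the left side of (14) is at most $-cj$.

By (13), $y_j=\epsilon+O_j(\epsilon^2)$. The $\epsilon$-coefficient of $w_j$ is $O(4^{-j})$, and its $\epsilon^2$-coefficient is bounded. So the $\epsilon^2$-coefficient of the right side of (14) is $-aj/\log B+O(1)$. Thus $a>0$, and we rescale $y$ so that $a=1$.

### 7.2 Real orbits

Work in a small box $|X|,|y|,\|w\|\le\delta$. By Proposition 7, we may assume that all orbits with $\beta$ near $\beta_c$ start at distance much less than $\delta$ from the origin.

By (13), $\|w'\|\le\frac12\|w\|+C_1y^2$. The region $\mathcal C=\{\|w\|\le8C_1y^2\}$ is therefore forward invariant, and its points with $y\ne0$ map to its interior. Outside $\mathcal C$ we have $\|w'\|\le\frac58\|w\|$ and $|X'-X|+y^2\le C\|w\|$. So an orbit either converges geometrically to a point $(X_\infty,0,0)$, or enters $\mathcal C$ near the origin with $y\neq0$.

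Within $\mathcal C$,
$$X'=X-y^2(1+O(\rho)),\qquad y'=y\,(1-X+O(\rho^2)).\tag{15}$$
Put $I=X^2-y^2$. Then
$$|I'-I|\le C\rho^2y^2\le C(X^2+|I|)(X-X').$$
Sum this between two times $k<l$, and put $\bar X=\max(|X_k|,|X_l|)$. Since $\bar X$ is small, we obtain
$$|I_l-I_k|\le C\bar X\big(\bar X^2+\min(|I_k|,|I_l|)\big).\tag{16}$$

In particular, the orbit stays in the box up to the *exit time* $j_*=\min\{j:X_j<-\delta/4\}$. If $j_*<\infty$, then (12) and (14) give
$$\tfrac12\le Q(\beta,h_{j_*})\le1-\delta'\tag{17}$$
for a fixed $\delta'>0$. By (F1), there is no exit when $\beta\ge\beta_c$. In that case $y_j,w_j\to0$, and
$$X_\infty=(Q(\beta)-1)\log B.\tag{18}$$

At $\beta_c$ we have $X_\infty=0$, and Corollary 4(a) excludes geometric convergence. So the critical orbit lies eventually in the interior of $\mathcal C$, and we may assume $y_j>0$. Letting $l\to\infty$ in (16) gives $I_j=O(X_j^3)$. Then (15) gives $X_{j+1}=X_j-X_j^2+O(X_j^3)$, and so
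$$X_j,\ y_j=j^{-1}+O(j^{-2}\log j).\tag{19}$$

### 7.3 Dependence on the temperature

Compare the orbit at $\beta_c+t$ with the critical orbit, from a large fixed time on. For small $|t|$, both lie in $\mathcal C$.

Write the difference of their $(X,y)$-coordinates as $U_j(2,-1)+W_j(1,1)$. These two vectors are eigenvectors of $\begin{pmatrix}0&-2\\-1&-1\end{pmatrix}$, with eigenvalues $1$ and $-2$. Let $\omega_j$ be the norm of the difference of the $w$-coordinates, and put
$$D_j=\max(|U_j|,\,|W_j|,\,j\omega_j/C_2),\qquad e_j=j^{-2}\log j+D_j .$$
As long as $D_j\le1/j$, the mean value theorem, (13) and (19) give
$$\begin{aligned}U_{j+1}&=(1+1/j)\,U_j+O(e_jD_j),\\ W_{j+1}&=(1-2/j)\,W_j+O(e_jD_j),\\ \omega_{j+1}&\le\tfrac12\omega_j+Cj^{-1}\max(|U_j|,|W_j|).\end{aligned}\tag{20}$$
For large $C_2$ this implies $D_{j+1}\le(1+1/j+Ce_j)D_j$.

Fix a small $\eta>0$ and put $n=\lfloor\eta|t|^{-1/2}\rfloor$. By induction, $D_j\le C|t|j$ for $j\le n$, with $C$ independent of $\eta$. Substituting back into (20), for $k\le j\le n$,
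$$\frac{U_j}{tj}=\frac{U_k}{tk}+O\Big(\frac{\log k}k+|t|j^2\Big),\qquad|W_j|\le C|t|\big(\log^2j+|t|j^3\big).\tag{21}$$
Let a dot denote the right derivative in $t$ at $0$. By (21), there is a real $\varkappa$ with
$$\dot U_j=\varkappa j+O(\log j),\qquad\dot W_j=O(\log^2j).$$

*We claim that $\varkappa>0$.* By GKS, the $\beta$-derivative of $2\beta\,m_{L_j/6}(\beta,h_j)^2$ is at least $2m_{L_j/6}^2$, which is bounded below at $\beta_c$. By Lemma 5 and (14),
$$(2\dot U_j+\dot W_j)/\log B+O(\dot D_j/j)\ge c.\tag{22}$$
Since $\dot D_j=O(j)$, this excludes $\varkappa<0$.

If $\varkappa=0$, then (20) gives $\dot D_j=O(\log^2j)$. The errors in the differentiated form of (20) are then $O(j^{-2}\log^3j)$. Summing backwards from infinity for $\dot U_j/j$, and forwards for $\dot W_j$, gives $\dot U_j,\dot W_j=O(j^{-1}\log^3j)$. This contradicts (22), and proves the claim.

Below, $o(1)$ refers to $t\to0$ at fixed $\eta$. In (21) take $j=n$, let $t\to0$, and then let $k\to\infty$. This gives $U_n=tn(\varkappa+O(\eta^2)+o(1))$. The critical orbit has $I_n=O(n^{-3})=o(|t|)$. Hence the orbit at $\beta_c+t$ satisfies
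$$X_n=\frac{1+O(\eta^2)+o(1)}n,\qquad I_n=6\varkappa t\,\big(1+O(\eta^2)+o(1)\big).\tag{23}$$
Define $\kappa=\sqrt{6\varkappa}/\log B$.

### 7.4 Conclusion

**The case $t>0$.** Here $0\le X_\infty\le X_n$, so (16) gives $X_\infty^2=I_n+O(n^{-3})$. Use (18) and (23), and let $\eta\to0$. We obtain $Q(\beta_c+t)-1\sim\kappa\sqrt t$.

**The case $t<0$.** Put $s=\sqrt{-I_n}$. While $j\ge n$ and $X_j\ge-X_n$, (16) gives $I_j=-s^2(1+o(1))$. By (15),
$$X_{j+1}=X_j-(X_j^2+s^2)(1+o(1)).$$
These increments are $o(s)$, so $\arctan(X_j/s)$ decreases by $s(1+o(1))$ at each step. Since $X_n/s\asymp1/\eta$, the orbit passes $-X_n$ after $(\pi+O(\eta)+o(1))/s$ steps.

After that time, (16) gives $y_j^2\ge X_j^2-C|X_j|^3\ge X_j^2/2$. Hence $1/|X_j|$ decreases by at least a constant at each step, and the orbit exits within $O(n)$ further steps. Adding the three stages and letting $\eta\to0$,
$$j_*\sim\frac\pi{\sqrt{6\varkappa|t|}},\qquad\log\frac1{h_{j_*}}\sim\frac\pi{\kappa\sqrt{|t|}} .$$

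Finally, let $\beta=\beta_c+t$. By GHS and (17),
$$\chi(\beta)\ge m(\beta,h_{j_*})/h_{j_*}\ge c/h_{j_*}.$$
By (17) and Corollary 4(b), $\chi(\beta)\le h_{j_*}^{-1-o(1)}$. Therefore $\log\chi(\beta)\sim\pi/(\kappa\sqrt{|t|})$, which completes the proof of Theorem 1. ∎
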